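\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{paralist}
\usepackage[colorlinks]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\numberwithin{equation}{section}
\newcounter{Mr}
\newtheorem{Result}[Mr]{\textbf{Main Result}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\def\leq{\leqslant}\def\geq{\geqslant}

\title[Absolute continuity of minimizing orbits]{Absolute continuity of minimizing orbits in weak KAM theory and Hopf rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37J51, 35F21, 37J40, 53C24}
\keywords{Hamilton-Jacobi equation, weak KAM theory, Mather measure, Liouville measure, Hopf rigidity}

\begin{document}

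\begin{abstract}
We study the action-minimizing orbits of an arbitrary Tonelli Hamiltonian with respect to the Liouville measure. On the $n$-torus, and on every closed $n$-manifold with first Betti number $n$, we prove that they have the absolute continuity properties of a family of KAM tori. Rotation vectors and cohomology classes have absolutely continuous distributions. Almost every ergodic component is a Mather measure with a density on the manifold, over which the linearized flow is an isometry composed with a linear shear. The density of rotation vectors obeys two sharp bounds. As applications, we show that the vanishing discount limit generates a nonsingular change of variables, and we bound the proportion of minimal geodesics by the centro-affine surface area of the stable unit ball. The case of equality contains the Burago-Ivanov theorem.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{s1}

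Throughout, $M$ is a closed connected smooth manifold of dimension $n$, with first Betti number $b$ and a smooth Riemannian metric $g$. We write $z=(x,p)$ for a point of $T^*M$, $\pi(z)=x$, and $m=dx\,dp$ for the Liouville measure. The volume of a subset $S$ of $M$ or of $\R^n$ is $|S|$, and determinants on $M$ are computed in $g$-orthonormal bases. We fix smooth closed $1$-forms $\eta=(\eta_1,\dots,\eta_b)$ representing a basis of $H^1(M;\Z)$. On the torus $\R^n/\Z^n$ one may take $\eta_i=dx_i$.

Given a Hamiltonian $H$ and $c\in\R^b$, there is exactly one number $\alpha(c)$ for which
\begin{equation}\label{HJ}\tag{HJ$_c$}
H\big(x,c\cdot\eta+Du(x)\big)=\alpha(c),\quad x\in M,
\end{equation}
has a viscosity solution. The vanishing discount limit of Davini, Fathi, Iturriaga and Zavidovique \cite{DFIZ} singles out one solution $u^0_c$. Chen, Cheng, Ishii and Zhao \cite{CCIZ} showed that a large class of contact approximations selects the same one. If the system is completely integrable, this family of solutions generates the change of variables $(x,c)\mapsto(x,c\cdot\eta+Du^0_c(x))$, and $c$ is the action variable. A basic problem of weak KAM theory, put forward in particular by Evans and Gomes \cite{EG}, is to decide how much of this picture survives for a general Hamiltonian.

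For a single class very little can be said, since Ma\~n\'e \cite{Mane} realized any flow on $M$ as the dynamics on an invariant graph. In this paper we consider all classes together, and ask what the minimizing orbits look like where they occupy positive volume in phase space.

Answers are known under additional hypotheses. For smooth nearly integrable systems, KAM tori fill a set of positive measure and form a Whitney smooth family \cite{Pos}. For systems without conjugate points on a torus, the phase space is continuously foliated by invariant graphs \cite{AABZ}; see \cite{CK, Arn08} for the regularity of such foliations. In the Riemannian case the metric is then flat, by the theorem of Burago and Ivanov \cite{BI}. Bialy \cite{Bia} estimated the measure of the minimal orbits for billiards and conformally flat tori. For twist maps of the annulus, Shi and Xue \cite{SX} recently proved that $\alpha'$ is singular when the Mather sets are uniformly hyperbolic, and that it has an absolutely continuous part when there is a positive measure family of KAM circles. We know of no structure theorem that assumes only positive measure. The difficulty is that the Mather sets need not be tori and have no known regularity in $c$. In higher dimensions they are not ordered either.

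\medskip
Our only assumptions are those of Tonelli:
\begin{enumerate}[\rm(T1)]
\item $H\in C^2(T^*M)$;
\item the fiberwise Hessian $H_{pp}$ is positive definite;
\item $H$ is superlinear in the fibers.
\end{enumerate}
Let $L$ be the Lagrangian, $\phi_t$ the Hamiltonian flow, and $z_t=\phi_t(z)=(x_t,p_t)$. Following Mather \cite{Mat}, we call the orbit of $z$ \emph{minimizing} if, on every compact time interval, $t\mapsto x_t$ minimizes the action among absolutely continuous curves with the same endpoints and the same integral of $\eta$. On a torus this is minimality in the universal cover. The set $\cG$ of all such $z$ is closed and invariant. It contains the Mather, Aubry and Ma\~n\'e sets of every class. Put
\[
\rho_T(z)=\frac1T\int_0^T\eta(\dot x_t)\,dt\in\R^b,\qquad \rho(z)=\lim_{T\to\infty}\rho_T(z).
\]
The \emph{rotation vector} $\rho(z)$ exists $m$-almost everywhere. We denote by $\beta$ the convex conjugate of $\alpha$, and by $\cM_c\subset M$ the projected Mather set of class $c$.

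\begin{Result}\label{R1}
Assume \mbox{\rm(T1)--(T3)}. If $b<n$, then $m(\cG)=0$. If $b=n$, the following hold.
\begin{enumerate}[\rm(1)]
\item The image of $m|_{\cG}$ under $\rho$ has a density $f$ with respect to Lebesgue measure.
\item For $m$-a.e.\ $z\in\cG$, the class $c(z)=\nabla\beta(\rho(z))$ is defined and $\alpha$ has a positive definite Hessian at $c(z)$. The image of $m|_\cG$ under $z\mapsto c(z)$ is absolutely continuous.
\item One has
\[
m|_{\cG}=\int_{\R^n}\sum_i f_{\rho,i}\,\mu_{\rho,i}\ d\rho ,
\]
where the sum is at most countable, $f_{\rho,i}>0$, and each $\mu_{\rho,i}$ is an ergodic Mather measure of rotation vector $\rho$ whose projection to $M$ is absolutely continuous.
\item Over each $\mu_{\rho,i}$, the linearized flow is an isometry of a measurable metric composed with a shear that grows linearly in time (see Theorem \ref{lin}). In particular all Lyapunov exponents vanish.
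\end{enumerate}
\end{Result}

Thus almost every minimizing orbit has a Diophantine rotation vector and satisfies Kolmogorov's nondegeneracy condition. These two hypotheses of KAM theory are therefore automatic. Up to a countable ambiguity, the $n$ components of $\rho$ form a complete system of measurable first integrals on $\cG$.

The density $f$ satisfies two sharp bounds. Put $d(c)=\min\{\det H_{pp}(z):H(z)\leq\alpha(c)\}$.

\begin{Result}\label{R2}
Assume \mbox{\rm(T1)--(T3)} and $b=n$. For a.e.\ $\rho$, with $c=\nabla\beta(\rho)$,
\begin{equation}\label{bounds}
f(\rho)\leq\frac{|\cM_c|^2}{d(c)}\qquad\text{and}\qquad f(\rho)\leq|M|\sqrt{\frac{\det D^2\beta(\rho)}{d(c)}}.
\end{equation}
Let $H=\frac12|p|^2+V(x)$, so that $d\equiv1$. If $f=|M|^2$ on a set of positive measure, or if $f=|M|\sqrt{\det D^2\beta}>0$ on a set of positive measure, then $(M,g)$ is a flat torus and $V$ is constant.
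\end{Result}

For a flat torus with constant potential both bounds are equalities. The rigidity statement is local: it involves an arbitrarily small set of rotation vectors, and allows conjugate points on all other orbits.

These results are nonlinear analogues of Kotani's theorem \cite{Kot} and of the Deift-Simon inequality \cite{DS} for ergodic Schr\"odinger operators, although the proofs are unrelated. The main tool is an entropy inequality for the joint distribution of the two endpoints and the mean velocity of a long minimizing segment (Theorem \ref{entropy}). It builds on two earlier ideas: comparing the Jacobian of the exponential map with the growth of a cover, as in Freire and Ma\~n\'e \cite{FM}, and averaging determinants of Jacobi tensors along the flow, as in Croke \cite{Cro}. The second bound in \eqref{bounds} starts from the convexity estimate of Evans and Gomes \cite{EG}.

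We do not construct angle variables. In particular, we do not prove that $\mu_{\rho,i}$ is isomorphic to a linear flow, nor that $c(z)$ is differentiable in any sense. The case $b>n$ is also left open.

\medskip
\noindent\emph{Application I:} For $\lambda>0$ let $u_c^\lambda$ solve $\lambda u+H(x,c\cdot\eta+Du)=\alpha(c)$, and let $u_c^0=\lim_{\lambda\to0}u^\lambda_c$. Wherever the derivative exists, set
\[
\Phi(x,c)=\big(x,\,c\cdot\eta(x)+Du^0_c(x)\big).
\]

\begin{Result}\label{R3}
Assume \mbox{\rm(T1)--(T3)} and $b=n$. There is a Borel set $\mathcal D\subset M\times\R^n$ such that $\Phi$ is a Borel isomorphism of $\mathcal D$ onto a subset of $\cG$ of full measure, $\Phi$ and $\Phi^{-1}$ preserve null sets, and $H\circ\Phi(x,c)=\alpha(c)$ on $\mathcal D$.

Moreover, $m(\cG)=0$ if for a.e.\ $c$ at least one of the following holds: $\det D^2\alpha(c)=0$; $|\cM_c|=0$; every ergodic Mather measure of class $c$ has a nonzero Lyapunov exponent.
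\end{Result}

\noindent\emph{Application II:} Let $H=\frac12|p|^2$. Then $\beta=\frac12\|\cdot\|^2$, where $\|\cdot\|$ is the stable norm. Let $K$ be its unit ball, $K^\circ$ the polar body, and $\omega_n$ the volume of the Euclidean unit ball. Let $\theta(g)\in[0,1]$ be the normalized Liouville measure of the unit vectors whose geodesics are minimizing.

\begin{Result}\label{R4}
For every closed Riemannian manifold with $b=n$,
\begin{equation}\label{affine}
\theta(g)\leq\frac1{\omega_n}\int_K\sqrt{\det D^2\beta}\ d\rho\leq\frac{\sqrt{|K|\,|K^\circ|}}{\omega_n}\leq1 .
\end{equation}
If $\theta(g)>0$ and the first inequality is an equality, then $(M,g)$ is a flat torus.
\end{Result}

The integral in \eqref{affine} is $1/n$ times the centro-affine surface area of $K$ (see \cite{Sch}). A torus without conjugate points has $\theta(g)=1$. Main Result \ref{R4} therefore contains Hopf's conjecture, proved in \cite{BI}, and our proof does not use that theorem.

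Here is the plan. Section \ref{s2} recalls the facts we need from Aubry-Mather theory. Section \ref{s3} proves the entropy inequality. Section \ref{s4} proves Main Result \ref{R1} and the bounds \eqref{bounds}. Section \ref{s5} treats the two applications. The cases of equality in Main Result \ref{R2} are settled in Section \ref{s6}, and Appendix \ref{app} contains a standard duality lemma for entropy.

\section{Preliminaries}\label{s2}

From now on $H$ satisfies (T1)--(T3). The sets $\{H\leq E\}$ are compact and invariant. We regard $L$ and $\eta$ as functions on $T^*M$ by evaluating them at the velocity $H_p(z)$. The rotation vector of a compactly supported invariant probability $\mu$ is $\int\eta\,d\mu$. Such a $\mu$ is a \emph{Mather measure} of class $c$ if $\int(L-c\cdot\eta)\,d\mu=-\alpha(c)$.

\begin{Pro}\label{known}\hfill
\begin{enumerate}[\rm(1)]
\item \cite{Mat} The functions $\alpha$ and $\beta$ are finite and convex. If $z\in\cG$ and $\rho_T(z)\to\rho$, then $\frac1T\int_0^TL(z_t)\,dt\to\beta(\rho)$.
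\item \cite{FS} For every $c$ there is $u_c\in C^1(M)$ such that $P_c:=c\cdot\eta+Du_c$ satisfies $H(x,P_c(x))\leq\alpha(c)$ on $M$.
\item \cite{FatB} Every viscosity solution $u$ of \eqref{HJ} is differentiable on $\cM_c$, and $c\cdot\eta+Du=P_c$ there.
\item \cite{Fat} If $u$ is a $C^1$ solution of \eqref{HJ}, then $Du$ is Lipschitz and the graph of $c\cdot\eta+Du$ is invariant.
\end{enumerate}
\end{Pro}

We fix one $P_c$ for each $c$. By Alexandrov's theorem \cite[Theorem 14.25]{Vil}, a finite convex function $\varphi$ on $\R^n$ is \emph{twice differentiable} at almost every $y$. This means that it has a second order Taylor expansion at $y$, and that its subgradients at $y+h$ equal $\nabla\varphi(y)+D^2\varphi(y)h+o(|h|)$.

\begin{Lem}\label{inj}
Let $T>0$. The map $z\mapsto(x_0,x_T,\rho_T(z))$ is injective on $\cG$.
\end{Lem}

\begin{proof}
If $z,z'\in\cG$ have the same image, their orbits have the same action on $[0,T]$. The curve that follows $x_t$ on $[-1,0]$ and $x'_t$ on $[0,T]$ is then a minimizer. By Tonelli's theorem it is $C^1$, so $z=z'$.
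\end{proof}

Let $\cG_0$ be the set of $z\in\cG$ for which the time averages of Dirac masses along the forward orbit converge weakly to an ergodic measure $\mu_z$ whose support contains $z$. We use the following form of the ergodic decomposition \cite{Oxt}. The set $\cG_0$ is Borel and invariant, $m(\cG\setminus\cG_0)=0$, and $z\mapsto\mu_z$ is Borel. The measure $\mu_z$ is carried by $\{z'\in\cG_0:\mu_{z'}=\mu_z\}$. If $W$ is an invariant Borel subset of
\[
\cG^E:=\cG_0\cap\{H\leq E\},
\]
then
\begin{equation}\label{dec}
m|_W=\int_W\mu_z\,dm(z).
\end{equation}
On $\cG_0$ we have $\rho(z)=\int\eta\,d\mu_z$. We write $\bar\mu=\pi_\#\mu$.

For $z=(x,p)$ define
\[
\begin{aligned}
D_c(z)&=L(z)-\langle P_c(x),H_p(z)\rangle+\alpha(c),\\
Q_c(z)&=H(x,P_c(x))-H(z)-\langle P_c(x)-p,H_p(z)\rangle .
\end{aligned}
\]
Since $L=\langle p,H_p\rangle-H$, we have
\begin{equation}\label{defect}
D_c(z)=Q_c(z)+\alpha(c)-H(x,P_c(x))\geq Q_c(z).
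\end{equation}
By Taylor's formula,
\begin{equation}\label{taylor}
Q_c(x,P_c(x)+t\xi)=\int_0^t s\,H_{pp}(x,P_c(x)+s\xi)(\xi,\xi)\,ds .
\end{equation}
In particular $Q_c>0$ off the graph of $P_c$.

\begin{Lem}\label{graph}
For $z\in\cG_0$ and $c\in\R^b$,
\begin{equation}\label{meandefect}
\int D_c\,d\mu_z=\beta(\rho(z))-c\cdot\rho(z)+\alpha(c).
\end{equation}
If $c\in\partial\beta(\rho(z))$, then $\mu_z$ is a Mather measure of class $c$, $x\in\cM_c$, $p=P_c(x)$ and $H(z)=\alpha(c)$. Consequently $(\pi,\rho)$ is injective on $\cG_0$, and on $\cG_0$ the energy is a locally bounded function of the rotation vector.
\end{Lem}

\begin{proof}
The function $\langle Du_c,H_p\rangle$ is the derivative of $u_c\circ\pi$ along the flow, so its integral vanishes. With Proposition \ref{known}(1) this gives \eqref{meandefect}. If $c\in\partial\beta(\rho(z))$, the right side of \eqref{meandefect} is zero. Then $\mu_z$ is a Mather measure of class $c$, and $D_c$ vanishes on its support, which contains $z$. The rest follows from \eqref{defect} and the local boundedness of $\partial\beta$.
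\end{proof}

We turn to the linearized flow. Minimizing orbits have no conjugate points, and the next statement holds along any such orbit.

\begin{Pro}[\cite{CI, Arn08}]\label{green}
Let $\mathcal V=\ker d\pi$ and $z\in\cG$. The \emph{Green bundle} $\mathcal E(z)=\lim_{t\to\infty}D\phi_{-t}\,\mathcal V(z_t)$ exists. It is Lagrangian, invariant and transverse to $\mathcal V(z)$. In the order of symmetric matrices, it lies between $D\phi_{-1}\mathcal V(z_1)$ and $D\phi_1\mathcal V(z_{-1})$, which are also transverse to $\mathcal V(z)$.
\end{Pro}

Thus $\mathcal E$ is Borel, and its slope is bounded on the compact set $\cG\cap\{H\leq E\}$. Identify $\mathcal E(z)$ with $T_xM$ through $d\pi$, and $\mathcal V(z)$ with $T_x^*M$. Since $D\phi_t$ is symplectic and preserves $\mathcal E$, in the splitting $\mathcal E\oplus\mathcal V$ it has the form
\[
D\phi_t(z)=\begin{pmatrix}A_t(z)&J_t(z)\\0&A_t(z)^{-*}\end{pmatrix}.
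\]
Here $A^{-*}$ is the inverse of the adjoint, and $J_t=\partial x_t/\partial p$. The cocycle $A_t$ is continuous in $t$. It and its inverse are bounded when $t$ and $H$ are bounded. Define positive definite symmetric maps $T_x^*M\to T_xM$ by
\[
Y_s(z)=A_s(z)^{-1}H_{pp}(z_s)A_s(z)^{-*},\qquad N_T(z)=\frac1T\int_0^TY_s(z)\,ds .
\]
The cocycle identity for $A_t$ gives
\begin{equation}\label{cov}
Y_{t+s}(z)=A_t(z)^{-1}\,Y_s(z_t)\,A_t(z)^{-*}.
\end{equation}
We shall also use the classical formula
\begin{equation}\label{jacobi}
J_T=T\,A_TN_T .
\end{equation}
To see it, put $C_t=A_t^{-1}J_t$. The chain rule gives $C_{t+s}(z)=C_t(z)+A_t^{-1}C_s(z_t)A_t^{-*}$. Since $C_s(z_t)=sH_{pp}(z_t)+o(s)$, the derivative of $C_t$ is $Y_t$, and \eqref{jacobi} follows.

\section{An entropy inequality for minimizing orbits}\label{s3}

Fix $E$, and a closed cube $\Pi\subset\R^b$ containing $\rho_T(z)$ for all $T>0$ and $z\in\cG^E$. Let $X=M\times M\times\Pi$, with the measure $d\sigma=dx\,dy\,d\rho$. We estimate the Jacobian of the endpoint map from above and from below.

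\begin{Lem}\label{count}
For every $\Psi\in C(X)$,
\[
\limsup_{T\to\infty}\ T^{-b}\int_{\cG^E}e^{\Psi(x_0,x_T,\rho_T)}\,|\det J_T|\,dm\leq\int_Xe^\Psi\,d\sigma .
\]
\end{Lem}

\begin{proof}
The integrals of $\eta$ over paths from $x$ to $y$ lie in a single coset $\Gamma_{x,y}$ of $\Z^b$. Apply the area formula to the $C^1$ map $p\mapsto x_T$ on $\cG^E\cap T_x^*M$. By Lemma \ref{inj}, distinct preimages of $y$ have distinct values of $T\rho_T\in\Gamma_{x,y}$. The expression under the limit superior is therefore at most
\[
\int_{M\times M}T^{-b}\sum_{k\in\Gamma_{x,y}\cap T\Pi}e^{\Psi(x,y,k/T)}\,dx\,dy .
\]
These Riemann sums converge uniformly in $(x,y)$ to $\int_\Pi e^{\Psi(x,y,\rho)}d\rho$.
\end{proof}

For $z\in\cG$ put
\[
\delta_T(z)=\log\det N_T(z)-\frac1T\int_0^T\log\det Y_s(z)\,ds .
\]
Since $\log\det$ is strictly concave, $\delta_T\geq0$, with equality only if $Y_s$ is constant on $[0,T]$. For fixed $T$, the function $\delta_T$ is bounded on $\cG^E$.

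\begin{Lem}\label{meanlog}
Let $W\subset\cG^E$ be an invariant Borel set. Then
\begin{equation}\label{logjac}
\int_W\log\frac{|\det J_T|}{T^n}\,dm=\int_W\big(\log\det H_{pp}+\delta_T\big)\,dm .
\end{equation}
Moreover, $\liminf_{T\to\infty}\int_W\delta_T\,dm\geq\int_W\delta_\tau\,dm$ for every $\tau>0$.
\end{Lem}

\begin{proof}
By \eqref{jacobi},
\[
\log\frac{|\det J_T|}{T^n}=\log|\det A_T|+\delta_T+\frac1T\int_0^T\big(\log\det H_{pp}(z_s)-2\log|\det A_s|\big)ds .
\]
The function $a(t)=\int_W\log|\det A_t|\,dm$ is continuous, and it is additive because $m|_W$ is invariant. Hence it is linear, and $a(T)=\frac2T\int_0^Ta(s)\,ds$. This proves \eqref{logjac}.

By \eqref{cov} and the concavity of $\log\det$,
\[
(T+S)\,\delta_{T+S}(z)\geq T\delta_T(z)+S\delta_S(z_T).
\]
Thus $T\mapsto T\int_W\delta_T\,dm$ is nonnegative and superadditive. Hence it is at least $\lfloor T/\tau\rfloor\,\tau\int_W\delta_\tau\,dm$, which gives the second claim.
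\end{proof}

For an invariant Borel set $W\subset\cG^E$, define a measure on $X$ by
\[
\Lambda_W=\int_W\bar\mu_z\otimes\bar\mu_z\otimes\mathrm{Dirac}_{\rho(z)}\ dm(z).
\]

\begin{The}\label{entropy}
If $b<n$, then $m(\cG)=0$. If $b=n$, then $\Lambda_W$ has a density $\Theta_W$ with respect to $\sigma$, and for every $\tau>0$
\begin{equation}\label{ent}
\int_X\Theta_W\log\Theta_W\,d\sigma+\int_W\big(\log\det H_{pp}+\delta_\tau\big)\,dm\leq0 .
\end{equation}
\end{The}

\begin{proof}
Suppose $m(\cG^E)>0$. By Lemma \ref{count} with $\Psi=0$ and Jensen's inequality, the mean of $\log|\det J_T|$ over $\cG^E$ is at most $b\log T+O(1)$. By \eqref{logjac} it is at least $n\log T-O(1)$. Hence $b\geq n$. As $E$ is arbitrary, the first assertion follows.

Now let $b=n$ and $\Psi\in C(X)$. In Lemma \ref{count} use the inequality $e^s\geq1+s$, with $s=\Psi+\log(T^{-n}|\det J_T|)$. With Lemma \ref{meanlog} this gives
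\begin{equation}\label{finiteT}
\limsup_{T\to\infty}\int_W\big(1+\Psi(x_0,x_T,\rho_T)\big)dm\leq\int_Xe^\Psi d\sigma-\int_W\big(\log\det H_{pp}+\delta_\tau\big)dm .
\end{equation}
For $z\in W$ we have $\rho_T(z)\to\rho(z)$. By the definition of $\mu_z$ and the uniform continuity of $\Psi$,
\[
\lim_{S\to\infty}\frac1S\int_0^S\Psi(x_0,x_T,\rho_T)\,dT=\int_M\Psi(\pi(z),y,\rho(z))\,d\bar\mu_z(y).
\]
By \eqref{dec}, the integral of the right side over $W$ is $\int\Psi\,d\Lambda_W$. Averaging in $T$ and using dominated convergence, we may therefore replace the left side of \eqref{finiteT} by $\int(1+\Psi)\,d\Lambda_W$. Lemma \ref{dual} now gives the conclusion.
\end{proof}

\section{Absolute continuity and the sharp bounds}\label{s4}

In the rest of the paper $b=n$. The third marginal of $\Lambda_{\cG^E}$ is $\rho_\#(m|_{\cG^E})$. By Theorem \ref{entropy} and Lemma \ref{graph},
\[
\rho_\#(m|_\cG)=f\,d\rho\quad\text{with } f\in L^1_{\rm loc}(\R^n).
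\]
This is part (1) of Main Result \ref{R1}. We disintegrate $m|_\cG=\int m_\rho\,d\rho$, where $m_\rho$ has mass $f(\rho)$ and is carried by $\{z\in\cG_0:\rho(z)=\rho\}$. For an ergodic measure $\mu$ put
\[
\Omega(\mu)=\pi\{z\in\cG_0:\mu_z=\mu\}.
\]
By Lemma \ref{graph}, the sets $\Omega(\mu)$ that belong to one rotation vector $\rho$ are pairwise disjoint Borel subsets of $\cM_c$, for any $c\in\partial\beta(\rho)$.

\begin{The}\label{structure}
For a.e.\ $\rho$ we have $m_\rho=\sum_if_i\mu_i$, an at most countable sum with $f_i>0$. The $\mu_i$ are distinct ergodic Mather measures of rotation vector $\rho$, and $\bar\mu_i=h_i\,dx$. For every $i$ and every integer $\tau\geq1$,
\begin{equation}\label{star}
\log f_i+2\int_Mh_i\log h_i\,dx+\int\big(\log\det H_{pp}+\delta_\tau\big)\,d\mu_i\leq0 .
\end{equation}
\end{The}

\begin{proof}
By Lemma \ref{graph}, $\cG^E$ is a union of level sets of $\rho$ in $\cG_0$. It suffices to treat those levels, for a fixed $E$. Write $\Lambda=\Lambda_{\cG^E}$, and let $\Theta$ be a Borel version of its density. By \eqref{dec} and the uniqueness of disintegrations, for almost every such $\rho$,
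\begin{equation}\label{fiber}
m_\rho=\int\mu_z\,dm_\rho(z),\qquad\int\bar\mu_z\otimes\bar\mu_z\,dm_\rho(z)=\Theta(x,y,\rho)\,dx\,dy .
\end{equation}

Fix such a $\rho$. Among the disjoint sets $\Omega(\mu)$ belonging to $\rho$, at most countably many have positive volume. Call them $\Omega_i=\Omega(\mu_i)$. Let $Z$ be the set of pairs $(x,y)$ that lie in one and the same of the remaining sets. It is Borel, because $x\mapsto\mu_{(x,P_c(x))}$ is a Borel map on a Borel set. Each section of $Z$ has zero volume, so $Z$ is null by Fubini's theorem. On the other hand, $\bar\mu_z\otimes\bar\mu_z(Z)=1$ whenever $\rho(z)=\rho$ and $\mu_z$ is none of the $\mu_i$. By \eqref{fiber}, such $z$ form an $m_\rho$-null set.

Put $f_i=m_\rho\{z:\mu_z=\mu_i\}$ and discard the indices with $f_i=0$. Then \eqref{fiber} shows that $m_\rho=\sum f_i\mu_i$, that $\bar\mu_i=h_i\,dx$, and that
\begin{equation}\label{theta}
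\Theta(x,y,\rho)=f_i\,h_i(x)h_i(y)\quad\text{a.e.\ on }\Omega_i\times\Omega_i .
\end{equation}

It remains to localize \eqref{ent}. Since $s\log s$ is bounded below, \eqref{ent} implies $\log\Theta\in L^1(\Lambda)$. Hence
\[
e(z)=\iint\log\Theta(x,y,\rho(z))\,d\bar\mu_z(x)\,d\bar\mu_z(y)+\int\big(\log\det H_{pp}+\delta_\tau\big)\,d\mu_z
\]
is defined for a.e.\ $z\in\cG^E$, is integrable, and depends only on $\mu_z$. Let $W=\{e>0\}$ and
\[
W'=\{(x,y,\rho)\in X:(x,\rho)\in(\pi,\rho)(W)\}.
\]
As $(\pi,\rho)$ is Borel and injective on $\cG_0$, the set $W'$ is Borel. For the same reason, $\bar\mu_z\otimes\bar\mu_z\otimes\mathrm{Dirac}_{\rho(z)}$ is carried by $W'$ if $z\in W$, and by its complement otherwise. So $\Theta_W=1_{W'}\Theta$, and \eqref{ent} reads $\int_We\,dm\leq0$. Therefore $m(W)=0$, and $m_\rho(W)=0$ for a.e.\ $\rho$. By \eqref{theta}, $e(z)$ is the left side of \eqref{star} when $\mu_z=\mu_i$. This proves \eqref{star}.
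\end{proof}

Theorem \ref{structure} contains part (3) of Main Result \ref{R1}. Jensen's inequality gives $\int h_i\log h_i\,dx\geq-\log|\Omega_i|$. Hence, by \eqref{star},
\begin{equation}\label{chain}
d(c)f(\rho)=d(c)\sum_if_i\leq\sum_i|\Omega_i|^2\leq\Big(\sum_i|\Omega_i|\Big)^2\leq|\cM_c|^2 .
\end{equation}
This is the first bound in \eqref{bounds}. The second follows from the next proposition, since the graph of $P_c$ lies in $\{H\leq\alpha(c)\}$.

\begin{Pro}\label{tube}
Let $\rho_0$ be a Lebesgue point of $f$ at which $\beta$ is twice differentiable, and let $c=\nabla\beta(\rho_0)$. Then
\[
f(\rho_0)\leq\sqrt{\det D^2\beta(\rho_0)}\int_M\frac{dx}{\sqrt{\det H_{pp}(x,P_c(x))}} .
\]
\end{Pro}

\begin{proof}
Let $\Sigma\geq D^2\beta(\rho_0)$ be a positive definite matrix. Put $q(h)=\frac12\Sigma h\cdot h$ and
\[
S_r=\{\rho_0+h:q(h)\leq r^2\},\qquad W_r=\{z\in\cG_0:\rho(z)\in S_r\}.
\]
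We have $\beta(\rho_0+h)-c\cdot(\rho_0+h)+\alpha(c)\leq q(h)+o(|h|^2)$. Let $a_n=\int_{\R^n}(1-\frac12|y|^2)_+\,dy$. By \eqref{dec} and \eqref{meandefect}, as $r\to0$,
\begin{equation}\label{lower}
\begin{aligned}
\int_{W_r}(r^2-D_c)\,dm&\geq\int_{S_r}\big(r^2-q(\rho-\rho_0)-o(r^2)\big)f(\rho)\,d\rho\\
&=\Big(\frac{a_nf(\rho_0)}{\sqrt{\det\Sigma}}+o(1)\Big)r^{n+2}.
\end{aligned}
\end{equation}
By \eqref{defect}, the left side is at most $\int_{T^*M}(r^2-Q_c)_+\,dm$. By \eqref{taylor}, $Q_c(x,P_c(x)+\xi)$ increases along rays in $\xi$. It equals $(\frac12+o(1))H_{pp}(x,P_c(x))(\xi,\xi)$ as $\xi\to0$, uniformly in $x$. Hence
\[
\int_{T^*M}(r^2-Q_c)_+\,dm=\Big(a_n\int_M\frac{dx}{\sqrt{\det H_{pp}(x,P_c(x))}}+o(1)\Big)r^{n+2}.
\]
Compare the two estimates, let $r\to0$, and then let $\Sigma\to D^2\beta(\rho_0)$.
\end{proof}

We can now prove part (2) of Main Result \ref{R1}.

\begin{The}\label{classes}
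Let $S$ be the set where $\beta$ is twice differentiable with invertible Hessian. Then $\rho(z)\in S$ for $m$-a.e.\ $z\in\cG$, and the preimage of a null set under $\nabla\beta|_S$ is null. For $m$-a.e.\ $z\in\cG$, $\alpha$ is twice differentiable at $c(z)$, and $D^2\alpha(c(z))=D^2\beta(\rho(z))^{-1}$.
\end{The}

\begin{proof}
By Proposition \ref{tube}, $f=0$ almost everywhere outside $S$. Each $\rho\in S$ satisfies, for some integer $k$,
\[
|\nabla\beta(\rho')-\nabla\beta(\rho)|\geq|\rho'-\rho|/k\quad\text{for all }\rho'\in S\text{ with }|\rho'-\rho|\leq1/k .
\]
So $S$ is a countable union of sets on which $\nabla\beta$ has a Lipschitz inverse, and preimages of null sets are null. The distribution of $c(z)$ is thus absolutely continuous, and Alexandrov's theorem applies to $\alpha$ at $c(z)$ for a.e.\ $z$. Finally, $c'\in\partial\beta(\rho+h)$ implies $\rho+h\in\partial\alpha(c')$. Expanding both relations to first order in $h$ gives $D^2\alpha\,D^2\beta=I$.
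\end{proof}

The term $\delta_\tau$ in \eqref{star} controls the linearized flow. By \eqref{jacobi},
\[
D\phi_t=\begin{pmatrix}A_t&0\\0&A_t^{-*}\end{pmatrix}\begin{pmatrix}I&tN_t\\0&I\end{pmatrix}.
\]
The following theorem is the precise form of part (4) of Main Result \ref{R1}.

\begin{The}\label{lin}
Let $\mu=\mu_i$ be as in Theorem \ref{structure}. There is a Borel field of inner products $G(z):T_xM\to T_x^*M$, with $\tr(GH_{pp})\in L^1(\mu)$, such that for every $t$
\[
A_t(z)^*G(z_t)A_t(z)=G(z)\quad\text{for $\mu$-a.e.\ }z .
\]
For $\mu$-a.e.\ $z$, $N_t(z)$ converges to a positive definite limit as $t\to\infty$. All Lyapunov exponents of $\mu$ vanish.
\end{The}

\begin{proof}
By \eqref{star} there is $C_0$ with $\int\delta_T\,d\mu\leq C_0$ for all integers $T\geq1$. Fix such a $T$, and for $s\in\R$ put
\[
G_{T,s}(z)=\Big(\frac1T\int_{-s}^{T-s}Y_r(z)\,dr\Big)^{-1}.
\]
By \eqref{cov},
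\begin{equation}\label{shift}
A_t(z)^*G_{T,s}(z_t)A_t(z)=G_{T,s-t}(z).
\end{equation}
Taking $t=s$ shows that $(G_{T,s}H_{pp})(z_s)$ is conjugate to $N_T(z)^{-1}Y_s(z)$. Let
\[
F(G)=\tr(GH_{pp})-n-\log\det(GH_{pp}).
\]
This is a nonnegative, convex and lower semicontinuous function of the positive semidefinite form $G$, and it is infinite when $G$ is degenerate. By the invariance of $\mu$,
\begin{equation}\label{avg}
\frac1T\int_0^T\!\!\int\tr(G_{T,s}H_{pp})\,d\mu\,ds=n,\qquad\frac1T\int_0^T\!\!\int F(G_{T,s})\,d\mu\,ds=\int\delta_T\,d\mu .
\end{equation}

Choose a Lipschitz function $\chi\geq0$ supported in $[\frac14,\frac34]$ with $\int\chi=1$, and set
\[
G_T=\frac1T\int\chi(s/T)\,G_{T,s}\,ds .
\]
By \eqref{avg}, the sequence $G_T$ is bounded in $L^1(\mu)$, and $\int F(G_T)\,d\mu\leq C_0\max\chi$. By \eqref{shift},
\[
A_t^*G_T(z_t)A_t-G_T(z)=\frac1T\int\Big(\chi\Big(\frac{s+t}T\Big)-\chi\Big(\frac sT\Big)\Big)G_{T,s}(z)\,ds .
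\]
For $T\geq4|t|$ only $s\in[0,T]$ contributes, so this is $O(|t|/T)$ in $L^1(\mu)$.

By Koml\'os' theorem \cite{Kom}, a sequence bounded in $L^1$ has a subsequence whose arithmetic means converge almost everywhere to an integrable limit. Apply it to $G_T$ in a Borel trivialization of $TM$, and call the limit $G$. The last estimate shows that $G$ is invariant. Convexity and Fatou's lemma give $\int F(G)\,d\mu<\infty$, so $G$ is positive definite almost everywhere.

The map $A_1$ lifts $\phi_1$ to the bundle of $G$-orthonormal frames, where it preserves the product of $\mu$ and Haar measure. By \eqref{cov}, for integer $k$, the matrix of $N_k(z)$ in a frame is the $k$-th Birkhoff average of the matrix of $N_1$. The latter is integrable, because $\int\tr(GN_1)\,d\mu=\int\tr(GH_{pp})\,d\mu$. So $N_k$ converges almost everywhere. The least eigenvalue of the limit is at least the Birkhoff average of the least eigenvalue of $N_1$, which is positive. Since $tN_t$ is increasing, the convergence extends to real $t$.

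Finally, $A_k$ and $A_k^{-1}$ are bounded along the returns to a set where $G$ and $G^{-1}$ are bounded. Their exponents therefore vanish, and so do those of the triangular cocycle $D\phi_t$.
\end{proof}

\section{Applications}\label{s5}

\subsection{Application I}

\begin{proof}[Proof of Main Result \ref{R3}]
Let $S$ be as in Theorem \ref{classes}, and choose a Borel set $S'\subset S$ with $|S\setminus S'|=0$. The set $\cG_1=\{z\in\cG_0:\rho(z)\in S'\}$ has full measure in $\cG$. By Lemma \ref{graph} and Proposition \ref{known}(3), on $\cG_1$ we have
\[
\Phi(\pi(z),c(z))=z,\qquad H(z)=\alpha(c(z)).
\]
So $(\pi,c)$ is an injective Borel map on $\cG_1$. It is then a Borel isomorphism onto its image, with inverse $\Phi$.

By Theorem \ref{structure}, $(\pi,\rho)_\#(m|_\cG)$ is absolutely continuous. By Theorem \ref{classes}, so is $(\pi,c)_\#(m|_\cG)$. Let $\mathcal D$ be the subset of $(\pi,c)(\cG_1)$ on which a Borel version of its density is positive. This set has the required properties.

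By Main Result \ref{R1}, for $m$-a.e.\ $z\in\cG$ none of the three listed conditions holds at $c(z)$. If one of them holds for almost every $c$, then $c(z)$ lies in a null set for a.e.\ $z\in\cG$. Hence $m(\cG)=0$.
\end{proof}

The proof works for any choice of solutions of \eqref{HJ}. The vanishing discount limit serves to make the choice canonical.

\subsection{Application II}

\begin{proof}[Proof of Main Result \ref{R4}]
The set $\cG$ is invariant under $p\mapsto sp$ for $s>0$. By homogeneity, $\alpha(c)=\beta(\rho)$ whenever $c\in\partial\beta(\rho)$. Lemma \ref{graph} then gives $|p|=\|\rho(z)\|$ on $\cG_0$. Therefore
\[
\theta(g)\,\omega_n|M|=m\big(\cG\cap\{|p|\leq1\}\big)=\int_Kf\,d\rho\leq|M|\int_K\sqrt{\det D^2\beta}\,d\rho,
\]
by the second bound in \eqref{bounds}.

The map $\nabla\beta$ is injective on the set $S$ of Theorem \ref{classes}, since $\beta$ is affine between two points with the same gradient. It sends $K\cap S$ into $K^\circ$. By the area formula, $\int_K\det D^2\beta\leq|K^\circ|$. The second inequality in \eqref{affine} now follows from the Cauchy-Schwarz inequality. The third is the Blaschke-Santal\'o inequality $|K||K^\circ|\leq\omega_n^2$ for symmetric convex bodies \cite{Sch}.

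If $\theta(g)>0$ and the first inequality is an equality, then $f=|M|\sqrt{\det D^2\beta}>0$ on a set of positive measure. Theorem \ref{rigid} below shows that $(M,g)$ is a flat torus.
\end{proof}

\section{The cases of equality in Main Result \ref{R2}}\label{s6}

In this section $H=\frac12|p|^2+V(x)$. Let $R$ be the curvature tensor of $g$. For $z=(x,p)$ with velocity $v$ put
\[
\cR(z)=R(\cdot,v)v+\nabla^2V(x),
\]
so that the Jacobi equation along an orbit is $\ddot\xi+\cR\xi=0$.

\begin{Lem}\label{curv}
Let $\mathcal L$ be a Lagrangian plane at $z$ transverse to the vertical, and let $B_t=d\pi\circ D\phi_t\circ(d\pi|_{\mathcal L})^{-1}$. If $B_t$ is a $g$-isometry for all $t\in[0,1]$, then $\cR(z)=0$.
\end{Lem}

\begin{proof}
In a parallel orthonormal frame, $B_t$ is an orthogonal matrix and $\ddot B+\cR B=0$. The matrix $B^{\top}\dot B$ is symmetric because $\mathcal L$ is Lagrangian, and antisymmetric because $B$ is orthogonal. Hence $\dot B=0$, and so $\cR(z)=0$.
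\end{proof}

Call $\rho$ \emph{flat} if $m_\rho$ is carried by $\{\cR=0\}$ and $\pi_\#m_\rho$ is a positive multiple of $dx$.

\begin{Lem}\label{eq1}
Almost every $\rho$ with $f(\rho)=|M|^2$ is flat.
\end{Lem}

\begin{proof}
All the inequalities in \eqref{chain} are equalities, and so are those used to derive it from \eqref{star} with $\tau=1$. Hence there is a single component $\mu_1$, its density is $h_1=1/|M|$, and $\int\delta_1\,d\mu_1=0$. For $\mu_1$-a.e.\ $z$ we get $Y_s(z)=Y_0(z)$ for all $s\in[0,1]$. As $H_{pp}=g^{-1}$, this says that $A_s(z)$ is a $g$-isometry. Now apply Lemma \ref{curv}.
\end{proof}

\begin{Lem}\label{eq2}
Almost every $\rho_0$ with $f(\rho_0)=|M|\sqrt{\det D^2\beta(\rho_0)}>0$ is flat.
\end{Lem}

\begin{proof}
We may assume that $\rho_0$ is as in Proposition \ref{tube}. We may also assume that it is a Lebesgue point of $\rho\mapsto\int\varphi\circ\pi\,dm_\rho$ for all $\varphi$ in a countable dense subset of $C(M)$. We keep the notation of the proof of Proposition \ref{tube}, with $\Sigma=D^2\beta(\rho_0)$ and $P=P_c$. Here $Q_c=\frac12|p-P(x)|^2$ and $D_c=Q_c+w(x)$, where $w=\alpha(c)-H(\cdot,P)\geq0$. Let $U_r=\{Q_c\leq r^2\}$.

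We first show that the tube $U_r$ is almost invariant. The hypothesis on $f(\rho_0)$ gives $m(W_r)=(1+o(1))\,m(U_r)$. Subtracting \eqref{lower} from $\int_{U_r}(r^2-Q_c)\,dm=a_n|M|r^{n+2}$ gives
\[
\int_{U_r\setminus W_r}(r^2-Q_c)\,dm+\int_{W_r\setminus U_r}(Q_c-r^2)\,dm+\int_{W_r}w\,dm=o(r^{n+2}),
\]
and the three terms are nonnegative. The first one shows that $m(U_{sr}\setminus W_r)=o(r^n)$ for every $s\in(0,1)$. It follows that
\begin{equation}\label{symdiff}
m(U_r\triangle W_r)=o(r^n).
\end{equation}
Since $W_r$ and $m$ are invariant, for every $t$ we obtain
\begin{equation}\label{almostinv}
m\big(U_r\triangle\phi_{-t}(U_r)\big)=o(r^n).
\end{equation}

The measure $\pi_\#m_{\rho_0}$ is the weak limit of $\pi_\#(m|_{W_r})/|S_r|$. By \eqref{symdiff} it is a multiple of $dx$, of mass $f(\rho_0)>0$. Also by \eqref{symdiff}, $\int_{U_r}w\,dm=o(r^n)$, so $w\equiv0$. Thus $u_c$ is a $C^1$ solution of \eqref{HJ}. By Proposition \ref{known}(4), $P$ is Lipschitz and its graph is invariant. Let $\psi_t(x)=\pi\phi_t(x,P(x))$ be the induced bi-Lipschitz flow on $M$.

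Let $x$ be a point of differentiability of $P$. Then $\psi_t$ is differentiable at $x$ with invertible derivative $B_t$, and $P$ is differentiable at $\psi_t(x)$. The tangent planes of the graph over these two points are Lagrangian and correspond under $D\phi_t$. Since $D\phi_t$ is symplectic, it maps a vertical vector $\xi$ to the sum of a vector tangent to the graph and the vertical vector $B_t^{-*}\xi$. Hence
\[
\lim_{r\to0}r^{-2}\,Q_c\big(\phi_t(x,P(x)+r\xi)\big)=\tfrac12|B_t^{-*}\xi|^2 .
\]
Rescale the fibers by $r$ in \eqref{almostinv} and apply Fatou's lemma. For a.e.\ $x$, the ellipsoid $\{|B_t^{-*}\xi|^2\leq2\}$ and the ball $\{|\xi|^2\leq2\}$ then agree up to a null set, so $B_t$ is a $g$-isometry. For a.e.\ $x$ this holds for all rational $t$, and by continuity for all $t$.

By Lemma \ref{curv}, $\cR(x,P(x))=0$ for almost every $x$, hence for every $x$. By Lemma \ref{graph}, $m_{\rho_0}$ is carried by the graph of $P$. So $\rho_0$ is flat.
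\end{proof}

\begin{The}\label{rigid}
If $f=|M|^2$ on a set of positive measure, or if $f=|M|\sqrt{\det D^2\beta}>0$ on a set of positive measure, then $(M,g)$ is a flat torus and $V$ is constant.
\end{The}

\begin{proof}
By Lemmas \ref{eq1} and \ref{eq2}, there is a set of flat rotation vectors of positive measure. Integrating $m_\rho$ over it shows that $\pi_\#(m|_{\{\cR=0\}})$ dominates a positive multiple of $dx$. So for a.e.\ $x$, the polynomial $p\mapsto\cR(x,p)$ vanishes on a set of positive measure, and hence identically. By continuity, $\nabla^2V$ and all sectional curvatures vanish on $M$. Thus $V$ is constant and $g$ is flat. By Bochner's theorem, a closed flat manifold with $b=n$ is a torus.
\end{proof}

This completes the proof of Main Result \ref{R2}.

\appendix

\section{}\label{app}

We include the form of the variational principle for entropy used in Theorem \ref{entropy}.

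\begin{Lem}\label{dual}
Let $\sigma$ and $\Lambda$ be finite Borel measures on a compact metric space $X$. Suppose that
\[
\int(1+\Psi)\,d\Lambda-\int e^\Psi\,d\sigma\leq C\quad\text{for all }\Psi\in C(X).
\]
Then $\Lambda=\Theta\sigma$ for some density $\Theta$, and $\int\Theta\log\Theta\,d\sigma\leq C$.
\end{Lem}

\begin{proof}
A bounded Borel function is the $(\sigma+\Lambda)$-a.e.\ limit of a uniformly bounded sequence of continuous functions. So the hypothesis holds for all bounded Borel $\Psi$. If $\sigma(Z)=0$, take $\Psi=k1_Z$ and let $k\to\infty$ to get $\Lambda(Z)=0$. Hence $\Lambda=\Theta\sigma$.

Let $\Psi_k$ be $\log\Theta$ truncated to $[-k,k]$. The function $s\mapsto(1+s)\Theta-e^s$ increases as $s$ moves from $0$ towards $\log\Theta$. So $(1+\Psi_k)\Theta-e^{\Psi_k}\geq\Theta-1$, and the left side converges pointwise to $\Theta\log\Theta$. Fatou's lemma gives the result.
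\end{proof}

\end{document}
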